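\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\tO}{\widetilde O}
\newcommand{\Go}{\Gamma_{\rm out}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Resonances in strips]{Resonances in strips for hyperbolic trapped sets:\\ lower bounds and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider compact perturbations of the Euclidean Laplacian with a non-empty hyperbolic trapped set. If the Maslov factors of the closed orbits are trivial, or more generally if the dynamical zeta function is not entire, then one fixed strip contains at least $r^{1-o(1)}$ resonances up to frequency $r$, along a sequence $r\to\infty$. No separation of the periods is assumed, and the exponent $1$ is optimal. Hyperbolic trapping alone is not enough: for every $n\ge3$ we construct a metric on $\R^n$ with a hyperbolic trapped set and only finitely many resonances in each strip. This disproves the modified Lax--Phillips conjecture for metric scattering.
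\end{abstract}
\maketitle

\section{Introduction}

Let $M=M_0\sqcup M_1$ be a smooth manifold of dimension $n\ge2$, with $M_1$ compact and $M_0\simeq\R^n\setminus B(0,R_0)$. As in Schenck \cite{Sch}, $P$ is a positive, self-adjoint, elliptic, classical pseudodifferential operator of order two, with vanishing subprincipal symbol, which coincides with $-\Delta$ on $M_0$. The main example is $P=-\Delta_g$. Let $q$ be the square root of the principal symbol, $\Phi^t$ its Hamiltonian flow, and $\Gamma$ the union of the bounded orbits in $q^{-1}(1)$. Throughout the paper we assume that
\[
\Gamma\text{ is non-empty and hyperbolic.}
\]

The resonances $\lambda_j$ are the poles of the continuation of $(P-\lambda^2)^{-1}$ from $\Im\lambda>0$, repeated according to multiplicity. When $n$ is even we only keep those in a fixed conic neighbourhood of the real axis, on the sheets adjacent to the physical half-plane. We study
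\[
N_A(r)=\sharp\{j:\ |\Im\lambda_j|\le A,\ |\Re\lambda_j|\le r\}.
\]

The modified Lax--Phillips conjecture, formulated by Ikawa for obstacles \cite{Ika}, predicts that trapping makes $N_A$ unbounded for some $A$. Quantitative results have the following form: for each $\epsilon>0$, a strip of width $O(1/\epsilon)$ contains $r^{1-\epsilon}$ resonances, at least along a sequence. They are due to Guillop\'e and Zworski for hyperbolic surfaces \cite{GZ}, to Petkov for convex obstacles with Neumann conditions \cite{Pet02}, and to Chaubet and Petkov for analytic convex obstacles with Dirichlet conditions \cite{CP}. See \cite{Pet26} for the status of the smooth Dirichlet problem, and \cite{JZ,JT} for Pollicott--Ruelle resonances. In the present setting, Theorem~1 of \cite{Sch} states that
\begin{equation}\label{eq:sch}
N_{2n/\epsilon}(r)\ge Cr^{1-\epsilon\Theta},\qquad r\ge r_0(\epsilon),
\end{equation}
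under two further assumptions. The periods must be \emph{minimally separated}, meaning that every window $[T-\frac12,T]$ with $T$ large contains a tight cluster of periods between two gaps of size $e^{-\nu T}$. In even dimensions, $0$ must not be a resonance.

We remove both assumptions and reach the exponent $1$ in a fixed strip. What matters instead is the phases of the closed orbits. Let $\mathscr P$ be the set of closed orbits, iterates included. For $\gamma\in\mathscr P$ let $\ell(\gamma)$ be the period, $\ell^\sharp(\gamma)$ the primitive period, $P_\gamma$ the linearized Poincar\'e map, and $\sigma_\gamma\in\{\pm1,\pm i\}$ the Maslov factor of the Duistermaat--Guillemin formula \cite{DG}. Put
\[
a_\gamma=\frac{\sigma_\gamma\,\ell^\sharp(\gamma)}{|\det(1-P_\gamma)|^{1/2}},\qquad
\eta(s)=\sum_{\gamma\in\mathscr P}a_\gamma e^{-s\ell(\gamma)},\qquad
\theta=\inf_{\gamma\in\mathscr P}\frac{\log|\det P_\gamma|_{E^u}|}{2\ell(\gamma)}.
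\]
The series converges for large $\Re s$. For $P=-\Delta_g$, all the $\sigma_\gamma$ equal $1$ when the closed geodesics have no conjugate points, for instance when the curvature is non-positive along $\Gamma$.

\begin{thm}\label{thm:pos}
Assume that $\sigma_\gamma=1$ for every $\gamma\in\mathscr P$.

(a) For all sufficiently large $A$,
\[
\liminf_{r\to\infty}\frac{\log N_A(r)}{\log r}\ge1-\frac{(n-1)\theta}{A-\theta}.
\]

(b) At least one of the following holds:
\[
\liminf_{r\to\infty}\frac{\log N_A(r)}{\log r}\ge1\ \text{ for every }A>\theta,
\qquad\text{or}\qquad
\limsup_{r\to\infty}\frac{\log N_A(r)}{\log r}>1\ \text{ for some }A.
\]
\end{thm}

Part (a) gives \eqref{eq:sch} with $\Theta=\theta/2$. For arbitrary Maslov factors we use Ikawa's condition on the zeta function.

\begin{thm}\label{thm:zeta}
If $\eta$ does not extend to an entire function, there is $A>0$ such that
\[
\limsup_{r\to\infty}\frac{\log N_A(r)}{\log r}\ge1.
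\]
\end{thm}

The exponent $1$ cannot be raised. Take $d\varrho^2+f(\varrho)^2d\vartheta^2$ with $f>0$ even and convex, $f''(0)>0$, and $f=|\varrho|$ near infinity. Its quotient by $(\varrho,\vartheta)\mapsto(-\varrho,\vartheta+\pi)$ has one Euclidean end, non-positive curvature and a single trapped geodesic, so $N_A(r)=O(r)$ for every $A$ by \cite{SZ07}.

One would like to drop the hypothesis on the phases altogether. Our main result is that this is impossible.

\begin{thm}\label{thm:counter}
For every $n\ge3$ there is a smooth metric $g$ on $\R^n$, Euclidean outside a compact set, such that:

(i) the trapped set is non-empty and hyperbolic, with positive topological entropy;

(ii) for some $\ell_*>0$, every period is a multiple of $\ell_*$, and every large multiple is a period;

(iii) for every $A>0$, the operator $-\Delta_g$ has only finitely many resonances with $|\Im\lambda|\le A$.
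\end{thm}

So the modified Lax--Phillips conjecture fails for metrics, and so does the lower bound in the fractal Weyl law. After a dilation $\ell_*$ is as small as we wish, and the periods are then minimally separated. Theorem~\ref{thm:counter} therefore contradicts \cite[Theorem~1]{Sch} as stated. The step responsible is Lemma~16 there (we use the arXiv numbering), which deduces $\sigma_\gamma=1$ from hyperbolicity. It needs the unstable spaces to be transverse to the fibres, and this fails when there are conjugate points. The proof in \cite{Sch} thus relies on the hypothesis of Theorem~\ref{thm:pos}.

In our example, a wave front comes back to itself along four branches, with $0,1,2,3$ focal points. Branches $j$ and $j+2$ have the same length and the same linear part, so they interfere destructively. The wave front can be invariant because the stable and unstable Cantor sets lie in orthogonal directions, as in the familiar counterexample to the fractal uncertainty principle in the plane. This is where $n\ge3$ is used. Resonant states then converge to eigenfunctions of a weighted transfer operator, which has no non-zero eigenvalue.

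Several earlier ideas enter here. The link between transfer operators and scattering in phase space is due to Faure, Roy and Sj\"ostrand \cite{FRS}, and we use norms of the type introduced by Baladi and Tsujii \cite{BT}. J\'ez\'equel \cite{Jez} constructed horseshoes with complex weights and no Ruelle resonances. Degenerate spectra occur in Walsh models of open quantum maps \cite{NZ}, and interference between trapped trajectories is studied in \cite{BFRZ}.

We do not prove a bound $N_A(r)\ge cr$. We also leave open whether Theorem~\ref{thm:counter} has an analogue for $n=2$ or for obstacles.

\section{The trace formula for resonances}

Let $u(t)$ be the distributional trace of $2\cos t\sqrt P$, regularized by subtracting the free wave group. We use two known facts. First, $\sharp\{j:|\lambda_j|\le r\}=O(r^n)$ \cite{SZ91,Vod}. Second,
\begin{equation}\label{eq:poisson}
u(t)=\sum_je^{-it\lambda_j}+v(t),\qquad t>0,
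\end{equation}
where $v$ is smooth and each of its derivatives is polynomially bounded for $t\ge1$. For odd $n$ one has $v=0$ \cite{SZ94}. For even $n$, by \cite[Theorem~1]{Zw98}, $v$ is the sum of a constant, the Fourier transform of a compactly supported distribution, and a function with rapidly decreasing derivatives. No assumption at $\lambda=0$ is needed for this.

Fix $\phi\in C_0^\infty((-1,1))$ with $\phi\ge0$ and $\sum_{k\in\mathbb Z}\phi(t-k)=1$, so that $\phi(0)=1$. Set
\[
\phi_T(t)=\phi(t-T),\qquad S_T(\lambda)=\sum_{\gamma\in\mathscr P}a_\gamma\,\phi_T(\ell(\gamma))\,e^{i\lambda\ell(\gamma)}.
\]

\begin{prop}\label{prop:trace}
There are $c,\kappa>0$ such that, uniformly for $2\le T\le c\log\lambda$,
\[
\langle u,\phi_T(t)e^{i\lambda t}\rangle=S_T(\lambda)+O(\lambda^{-\kappa}).
\]
\end{prop}

Apart from the Maslov factors and the value of $\kappa$, this is the long-time formula of \cite[Proposition~6]{Sch}; see also \cite{JPT}. We give an independent proof in Section~\ref{sec:trace}.

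\section{Closed orbits of hyperbolic flows}

\begin{lem}\label{lem:orbits}
The set $\mathscr P$ is non-empty, and there is $C>0$ such that the following hold for $T\ge1$.

(i) At most $e^{CT}$ closed orbits have period $\le T$. Moreover $\|(1\pm P_\gamma)^{-1}\|\le C$, and $|\det(1-P_\gamma)|$ is comparable to $|\det P_\gamma|_{E^u}|$.

(ii) Let $\rho\in\gamma$ and $\rho'\in\gamma'$, with periods $\le T$. If $d(\rho,\rho')+|\ell(\gamma)-\ell(\gamma')|\le e^{-CT}$, then $\gamma=\gamma'$ and $\rho,\rho'$ lie on a short arc of $\gamma$.

(iii) If $t\ge1$ and $|q(\rho)-1|+d(\Phi^t\rho,\rho)\le\delta\le1/C$, then $d(\rho,\gamma)+|t-\ell(\gamma)|\le C\delta$ for some $\gamma\in\mathscr P$.
\end{lem}

\begin{proof}
Parts (i) and (ii) are standard consequences of hyperbolicity and expansivity \cite{KH}. In (iii) we may assume $q(\rho)=1$ by homogeneity. Since orbits in $M_0$ are straight lines, the segment from $\rho$ to $\Phi^t\rho$ stays in a fixed compact set. Repeated periodically it is a pseudo-orbit, and limits of such pseudo-orbits as $\delta\to0$ are bounded orbits. So the segment is close to $\Gamma$, and the Anosov closing lemma applies. Applying (iii) to a recurrent point of $\Gamma$ shows that $\mathscr P\ne\emptyset$.
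\end{proof}

\section{Counting scattering poles}

Instead of isolating one period, we bound from below the average
\[
I(T,r)=\frac1r\int_0^r|S_T(\lambda)|\,d\lambda .
\]

\subsection{From averages to resonances}

\begin{lem}\label{lem:count}
For each $\Theta>0$ there is $\epsilon_0>0$, locally uniform in $\Theta$, with the following property. Let $0<\epsilon<\epsilon_0$ and $0<A\le B$. If $r$ is large, $T=\epsilon\log r+O(1)$ and $I(T,r)\ge e^{-\Theta T}$, then
\begin{equation}\label{eq:count}
r^{1-\epsilon\Theta}\le C\left(N_A(2r)+r^{-\epsilon A}N_B(2r)+r^{n-\epsilon B}\right),
\end{equation}
with $C$ independent of $r$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:orbits}, $|S_T|\le e^{CT}$ on $\R$, so $[0,\sqrt r]$ contributes $O(r^{-1/4})$ to $I(T,r)$ when $\epsilon$ is small. For $\sqrt r\le\lambda\le r$, Proposition~\ref{prop:trace}, formula \eqref{eq:poisson} and the Paley--Wiener estimate give
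\[
|S_T(\lambda)|\le C_K\sum_je^{-(T-1)|\Im\lambda_j|}\langle\lambda-\lambda_j\rangle^{-K}+O(r^{-\kappa/2})
\]
for every $K$. Integrate in $\lambda$. The resonances with $|\lambda_j|>2r$ contribute $O(r^{-\infty})$, so with $\kappa'=\min(\kappa/2,1/4)$,
\[
I(T,r)\le\frac Cr\sum_{|\lambda_j|\le2r}e^{-(T-1)|\Im\lambda_j|}+O(r^{-\kappa'}).
\]
The remainder is negligible if $\epsilon\Theta<\kappa'$. It remains to split the sum at the depths $A$ and $B$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pos}}

Let $\Theta>\theta$. Choose $\gamma_0$ with $\log|\det P_{\gamma_0}|_{E^u}|<2\Theta\ell(\gamma_0)$, and let $T=k\ell(\gamma_0)$. The Fej\'er kernel $F(t)=(2\sin(t/2)/t)^2$ and all the $a_\gamma$ are non-negative. Hence, for large $k$ and every $r$,
\[
2I(T,r)\ge\frac1r\int_{-r}^r\Big(1-\frac{|\lambda|}r\Big)e^{-i\lambda T}S_T(\lambda)\,d\lambda
=\sum_\gamma a_\gamma\phi_T(\ell(\gamma))F\big(r(\ell(\gamma)-T)\big)\ge a_{\gamma_0^k}\ge2e^{-\Theta T}.
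\]
So \eqref{eq:count} holds for all large $r$.

For (a), take $B=A$ and $\epsilon$ slightly larger than $(n-1)/(A-\Theta)$, which is allowed when $A$ is large. The last term of \eqref{eq:count} is then negligible, and $N_A(2r)\ge cr^{1-\epsilon\Theta}$. Now let $\epsilon\downarrow(n-1)/(A-\Theta)$ and $\Theta\downarrow\theta$.

For (b), suppose that the second alternative fails, so that $N_B(r)\le r^{1+o(1)}$ for every $B$. Given $A>\theta$, take $\Theta\in(\theta,A)$, any small $\epsilon$, and $B\ge A$ with $n-\epsilon B<1-\epsilon\Theta$. The last two terms of \eqref{eq:count} are negligible, and $N_A(2r)\ge cr^{1-\epsilon\Theta}$ for large $r$. Since $A$ does not depend on $\epsilon$, the first alternative holds. \qed

\subsection{Proof of Theorem \ref{thm:zeta}}

Positivity is replaced by a classical inequality of M\"untz--Sz\'asz type. If $f(\lambda)=\sum_{k=1}^Jc_ke^{i\lambda t_k}$ with real $t_k$, and $\mu>0$, then
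\begin{equation}\label{eq:muntz}
|f(0)|^2\le J\mu\int_0^\infty|f(\lambda)|^2e^{-\mu\lambda}\,d\lambda .
\end{equation}
To see this, let $B(t)=\prod_k\frac{t-t_k-i\mu/2}{t-t_k+i\mu/2}$ and write $1-B(t)=\int_0^\infty g(\lambda)e^{i\lambda t}d\lambda$. Then $2\pi\|g\|^2=\int|1-B|^2=2\int\Re(1-B)=2\pi J\mu$. Since $B(t_k+i\mu/2)=0$, we have $f(0)=\int_0^\infty gfe^{-\mu\lambda/2}d\lambda$, and Cauchy--Schwarz gives \eqref{eq:muntz}.

For large $\Re s$ we have $\eta(s)=\sum_{T\in\mathbb Z}S_T(is)$. If $\eta$ is not entire, this series fails to converge normally on some disc. So there are bounded $s_T$ with $|S_T(is_T)|\ge e^{-T}$ for infinitely many integers $T$.

For $|t|\le1$ write $e^{-s_Tt}=\int k_T(\xi)e^{i\xi t}d\xi$ with $|k_T(\xi)|\le C\langle\xi\rangle^{-2}$. This gives $\int|S_T(\xi)|\langle\xi\rangle^{-2}d\xi\ge e^{-CT}$. As $|S_T|\le e^{CT}$ on $\R$, there are a constant $C_1$ and real numbers $\xi_T$ with
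\[
|\xi_T|\le e^{C_1T},\qquad|S_T(\xi_T)|\ge e^{-C_1T}.
\]
Apply \eqref{eq:muntz} to $S_T(\xi_T+\cdot)$, with $J\le e^{CT}$, $r=e^{T/\epsilon}$ and $\mu=r^{-1}\log^2r$. For small $\epsilon$ we get
\[
e^{-2C_1T}\le e^{C_2T}(\log r)^2\left(I(T,r)+r^{-1}e^{C_2T}\right)+O(r^{-\infty}),
\]
with $C_2$ independent of $\epsilon$. Hence $I(T,r)\ge e^{-\Theta T}$ along a sequence, with $\Theta$ independent of $\epsilon$. The argument for Theorem~\ref{thm:pos}(b), applied along this sequence with any $A>\Theta$, completes the proof. \qed

\section{A metric with an affine horseshoe}

From now until the end of Section~\ref{sec:free}, $d=n-1\ge2$, $Q=[-1,1]^d$ and $j\in\{0,1,2,3\}$. We call four affine maps $f_j$ with diagonal linear parts $A_j$ a \emph{horseshoe} if, for some splitting of the coordinates $x=(x_u,x_s)$, $Q=Q_u\times Q_s$,
\[
f_j(f_j^-x_u,x_s)=(x_u,f_j^+x_s).
\]
Here the $f_j^-$ are contractions of ratio at most $1/8$ that map $Q_u$ onto disjoint subsets of its interior, and the $f_j^+$ do the same for $Q_s$. Let $K_u,K_s$ be the corresponding Cantor sets, and put
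\[
K=K_u\times K_s,\qquad V_j=f_j^-(Q_u)\times Q_s,\qquad H_j=f_j(V_j).
\]
The inverse maps $f_j^{-1}$ also form a horseshoe.

\begin{prop}\label{prop:geom}
There are a metric $g$ on $\R^n$, Euclidean outside a compact set, a cooriented hypersurface $\Sigma$ parametrized by a neighbourhood of $Q$, a horseshoe $(f_j)$ and numbers $\ell_j>0$ such that:

(i) $A_{j+2}=A_j$ and $\ell_{j+2}=\ell_j$ for $j=0,1$, and $\ell_1/\ell_0$ is rational;

(ii) for $x$ near $V_j$, the geodesic leaving $\Sigma$ at $x$ along the positive normal returns to $\Sigma$ at $f_j(x)$, along the positive normal, after length $\ell_j$, and passes exactly $j$ focal points of $\Sigma$, all simple;

(iii) the trapped set is hyperbolic and consists of the geodesics normal to $\Sigma$ at the points of $K$, with both orientations.
\end{prop}

This implies (i) and (ii) of Theorem~\ref{thm:counter}, since the periods are the positive numbers in $\ell_0\mathbb N+\ell_1\mathbb N$.

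We first build a model, given by a time-periodic Lagrangian
\[
L=\tfrac12|\dot y-X(t,y)|^2+V(t,y),\qquad y=(y_1,z)\in\R\times\R^{d-1},
\]
with momentum $\xi=\dot y-X$. One period consists of a fixed \emph{device} and a long \emph{lens}; the long stage plays the role of an anti-integrable limit \cite{AA}. We then realize the model in a thin solid torus of $\R^n$. For diagonal matrices $s$ and $C$, write
\[
D_s(y,\xi)=(y+s\xi,\xi),\qquad J_C(y,\xi)=(-C^{-1}\xi,Cy).
\]
A matrix in $SL_2(\R)$ with lower left entry $c\ne0$ equals $D_{s'}J_cD_s$ for some real $s,s'$.

\subsection{The device}

Choose $\omega\in(\pi,3\pi/2)$ with $-\omega\sin\omega=\sinh1$. Let $w\in C_0^\infty(\R^{d-1})$ vanish at two points $z^0,z^1$ and equal a quadratic form centred at each of them nearby, with Hessians
\[
w''(z^0)=\mathrm{Id},\qquad w''(z^1)=\diag(-\omega^2,1,\dots,1).
\]
A solution of $\ddot z=\nabla w(z)$ starting at rest from $z$ near $z^i$ has velocity $(\sinh1)(z-z^i)$ at time $1$. Fix disjoint closed balls $B_i$ centred at $z^i$ near which this holds. Let $\beta\in C_0^\infty(B_0\cup B_1)$ equal $1$ near $z^0$ and $z^1$.

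Let $G_0$ be a smooth function with $G_0'\ge1$ and $G_0'(y_1)=y_1^2$ for $y_1\le-2$. Let $G_1$ equal $G_0$ for $|y_1|\ge2$ and have exactly two critical points $\pm1$, with $G_1''=\pm1$ near $\pm1$. Put
\[
G(y)=(1-\beta(z))G_0(y_1)+\beta(z)G_1(y_1).
\]
For small $\delta>0$, take $\chi\in C_0^\infty(\R)$ equal to $1$ on $[-3,3]$, with $\sup|\chi'|\sup|w|\le\delta/2$. The \emph{core} of the device lasts two units of time and has $X=0$. Its potential is $V=\delta G$ in the first half and $V=\chi(y_1)w(z)$ in the second.

\begin{lem}\label{lem:core}
For small $\delta$, the only trajectories at rest at both ends of the core are the equilibria
\[
p_0=(1,z^0),\quad p_1=(-1,z^0),\quad p_2=(1,z^1),\quad p_3=(-1,z^1).
\]
\end{lem}

\begin{proof}
We have $\ddot y_1\ge-C\delta$, and $\dot y_1$ vanishes at both ends, so $\dot y_1=O(\delta)$. During the first half the trajectory meets $[-2,2]\times B_i$ for some $i$. Otherwise $\dot y_1$ would gain at least $\delta$ in that half and lose at most $\delta/2$ afterwards. Thus $|y_1|<3$ throughout.

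In the first half $\ddot z=O(\delta)$, so the final value of $\dot z$ is $(\sinh1)(z(0)-z^i)+O(\delta)$. Hence $z=z^i+O(\delta)$ throughout. There $\beta=1$, the equations decouple, and we get $z\equiv z^i$. Finally, $v=\dot y_1$ solves $\ddot v=\delta G_1''(y_1)v$ in the first half and vanishes at both ends of it. For small $\delta$ this forces $v=0$, and so $G_1'(y_1)=0$.
\end{proof}

Fix such a $\delta$. Near $(p_j,0)$ the map defined by the core is affine. Its linear part is $D_{s_j'}J_{C_j}D_{s_j}$, where $s_j,s_j'$ are diagonal and
\[
C_j=\diag(c_j,\sinh1,\dots,\sinh1),\qquad c_0=c_2=\sqrt\delta\sinh\sqrt\delta,\quad c_1=c_3=-\sqrt\delta\sin\sqrt\delta .
\]

Before and after the core we place a \emph{transport stage} of unit duration, with $V=0$ and $X\in C_0^\infty((0,1)\times\R^d;\R^d)$. Such a stage preserves the set $\{\xi=0\}$. Take four paths $y^j(t)$ that are pairwise distinct at each time. Take also positive diagonal matrices $E_j(t)$. Near $t=0$ and $t=1$ we require the paths to be constant and $E_j=\mathrm{Id}$. Choose $X$ so that
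\[
X=\dot y^j+\dot E_jE_j^{-1}(y-y^j)\qquad\text{near }y^j(t).
\]
In the variable $\tilde y=E_j^{-1}(y-y^j)$ the Lagrangian is $\frac12|E_j\dot{\tilde y}|^2$. So the stage acts near the $j$-th path as the translation from $y^j(0)$ to $y^j(1)$ composed with $D_{\int E_j^{-2}dt}$. The matrix $\int E_j^{-2}dt$ can be any positive diagonal matrix.

Fix distinct numbers $\alpha_j\in(-1,1)$ and a large number $s$. Since $d\ge2$, we can let the first stage carry $\alpha_je_1$ to $p_j$, with matrix $s-s_j$, and the second carry $p_j$ to $\alpha_je_2$, with matrix $s-s_j'$. The resulting device has two properties.
\begin{itemize}
\item[(D1)] Exactly four trajectories have $\xi=0$ at both ends. The $j$-th goes from $\alpha_je_1$ to $\alpha_je_2$.
\item[(D2)] Near $(\alpha_je_1,0)$ the device acts by $(y,\xi)\mapsto(\alpha_je_2,0)+D_sJ_{C_j}D_s(y-\alpha_je_1,\xi)$.
\end{itemize}

\subsection{The lens and the bounded trajectories}

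Let $\Lambda$ be large. Define $\nu=(\Lambda^2-s^2)^{-1/2}$, and define $T_1$ by $\cos\nu T_1=s/\Lambda$ with $\nu T_1<\pi/2$. The lens occupies $0\le t\le T_1$, with
\[
X=0,\qquad V=-\tfrac12\nu^2|y|^2\chi_1(|y|),
\]
where $\chi_1$ is non-increasing, compactly supported, and equal to $1$ on $[0,d]$. The device follows, and the period is $\tau=T_1+4$.

In the region $|y|\le d$, trajectories in the lens have the form
\begin{equation}\label{eq:lens}
y(t)=y^-\cos\nu t+y^+\cos\nu(T_1-t).
\end{equation}
Their initial data are $D_s(y^-,y^+/\Lambda)$ and their final data are $D_{-s}(y^+,-y^-/\Lambda)$. By (D2), one period through the $j$-th branch acts by
\begin{equation}\label{eq:affine}
(y^+,y^-)\mapsto\big(\Lambda C_j(y^+-\alpha_je_1),\ (\Lambda C_j)^{-1}y^-+\alpha_je_2\big).
\end{equation}
These maps preserve the plane
\[
\mathcal L=\{y_2^+=0,\ y_k^-=0\text{ for }k\ne2\}.
\]
In the coordinate $x=y^++y^-$ on $\mathcal L$ they induce affine maps $f_j$. For large $\Lambda$ these form a horseshoe with $x_s=x_2$ and $A_{j+2}=A_j$. For $x$ near $V_j$ the trajectory enters the device within $O(1/\Lambda)$ of $(\alpha_je_1,0)$, so \eqref{eq:affine} does apply to it.

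Choose $R\ge3$, independent of $\Lambda$, so that $X$, $G-G_0$, $\chi w$ and $\chi_1(|y|)$ are supported in the interior of
\[
\cC=\{|y_1|\le R,\ |z|\le R\}.
\]

\begin{lem}\label{lem:model}
For large $\Lambda$, the bounded trajectories of the model are exactly those of $\mathcal L$ with $x\in K$. They form a hyperbolic set, with one trajectory for each itinerary in $\{0,1,2,3\}^{\mathbb Z}$.
\end{lem}

\begin{proof}
Outside $\cC$ we have $\ddot z=0$ and $\ddot y_1\ge0$, and $\dot y_1$ gains at least $\delta$ per period. So a bounded trajectory satisfies $y_1\le R$ and $|z|\le R$.

Let $-Y$ be the minimum of $y_1$ during the first half of some core. There $\ddot y_1\ge-C$ and $y_1\le R$, so $y_1\le-Y/2+C'$ on an interval of length $1/2$. If $Y$ is large, then $\ddot y_1\ge\delta(Y/2-C')^2$ on that interval, whereas the oscillation of $y_1$ is at most $Y+R$. This bounds $Y$. At all other times $y_1$ is affine as long as $y_1<-R$. Hence $|y|$ is bounded independently of $\Lambda$.

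In the lens $\ddot y=O(\nu^2)$ and $T_1\asymp1/\nu$, so $\xi=O(1/\Lambda)$ at both ends of each device. By (D1) and compactness, each passage is close to one of the four special trajectories, and (D2) applies. In particular $|y|\le1$ at both ends of the lens. Inside it, $\frac{d^2}{dt^2}|y|\ge-\nu^2|y|$ wherever $y\ne0$, and $\nu T_1<\pi/2$. Sturm comparison gives $|y|\le\sqrt2$.

The trajectory is therefore a bounded orbit of the maps \eqref{eq:affine}, which expand $y^+$ and contract $y^-$. There is exactly one such orbit for each itinerary, and it lies in $\mathcal L$ over $K$.
\end{proof}

Fix $\Lambda$. We now compute the actions and the focal points.

\emph{Actions.} Both cosines in \eqref{eq:lens} are positive, so in the lens the trajectories of $\mathcal L$ form a field. Along them $\xi=\nabla_yS$, where $S(t,y)=\frac12y\cdot\xi$ is quadratic in $y$ and $dS/dt=L$. Since $\mathcal L$ is invariant, the quantity
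\[
\mathcal A_j=S(\text{start})+\int L\,dt-S(\text{end})
\]
is the same for all trajectories of $\mathcal L$ that go from one lens to the next through branch $j$. Evaluating it on the trajectory in (D1) gives $\mathcal A_j=\delta G_1((-1)^j)$. Thus $\mathcal A_{j+2}=\mathcal A_j$ and $\mathcal A_1>\mathcal A_0$.

\emph{Focal points.} The matrix $\partial y(t)/\partial x$ is diagonal, and its entries do not vanish in the lens. For $k\ne2$, the $k$-th entry enters the device with zero momentum. It never vanishes, except when $k=1$ and $j$ is odd. In that case it has one simple zero, which lies after the core because $\delta$ is small.

The second entry leaves the device with zero momentum, and we follow it backwards. For $j=0,1$ it never vanishes. For $j=2,3$ it is proportional to $\cos\omega t'$ in the second half of the core, where $t'\in[0,1]$ is backward time. This gives one zero. At $t'=1$ its value is $\cos\omega\in(-1,0)$ and its slope is $\sinh1>1$. So it has one more zero, in the first half of the core, and no other.

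Altogether $\det\partial y/\partial x$ has exactly $j$ zeros in one period, all simple.

\subsection{Embedding in $\R^n$}

Use polar coordinates $(r,2\pi t/\tau)$ on $\R^2$ and let $Z\in\R^{n-2}$. With $r_0=\tau/2\pi$, the Euclidean metric is $dr^2+dZ^2+(r/r_0)^2dt^2$. For small $\epsilon$ set
\[
r=2r_0+\epsilon y_1,\qquad Z=\epsilon z,\qquad V_\epsilon=\beta_\epsilon(t)V+\epsilon y_1.
\]
Here $\beta_\epsilon$ is smooth and periodic with values in $[0,1]$. It vanishes near the times at which $V$ jumps and equals $1$ at distance more than $\epsilon$ from them. For $y$ near $\cC$ define
\begin{equation}\label{eq:metric}
g_\epsilon^0=(1+2\epsilon^2V_\epsilon)\,dt^2+\epsilon^2|dy-X\,dt|^2.
\end{equation}

Outside $\cC$, the expression $1+2\epsilon^2V_\epsilon$ is a function of $(t,r)$ that is strictly increasing in $r$. It equals $1+o(1)$ for $|y_1|\le\epsilon^{-1/4}$. Extend it from this range to a smooth positive function $F_0(t,r)$, $r>0$, such that
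\[
\partial_rF_0>0,\qquad F_0\le(r/r_0)^2,\qquad F_0=(r/r_0)^2\ \text{ for }r\notin[r_0/2,3r_0].
\]
Let $\chi_0$ be non-increasing, compactly supported and equal to $1$ on $[0,1]$. Outside $\cC$ put
\[
g_\epsilon^0=dr^2+dZ^2+F\,dt^2,\qquad F=\chi_0(|Z|)F_0+(1-\chi_0(|Z|))(r/r_0)^2.
\]
This agrees with \eqref{eq:metric} near $\partial\cC$ and is Euclidean outside a compact set. Moreover
\begin{equation}\label{eq:convex}
\partial_rF>0\quad(r>0),\qquad Z\cdot\partial_ZF\ge0.
\end{equation}

Call a family of metrics \emph{admissible} if it has the form $g_\epsilon=g_\epsilon^0+\epsilon^2e_\epsilon$, where the symmetric tensors $e_\epsilon$ are supported in $\cC$ and tend to $0$ in $C^\infty$ in the coordinates $(t,y)$. For such a family, a graph $y(t)$ has length
\[
\int\big(1+\epsilon^2(L+o(1))\big)\,dt .
\]
The error tends to $0$ with all its derivatives in $(y,\dot y)$, locally uniformly in $(y,\dot y)$ and in $L^1$ in $t$. So the geodesics that are graphs, and their return map, converge to those of the model, with all derivatives in the initial data.

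\begin{lem}\label{lem:trapped}
For an admissible family and small $\epsilon$, the trapped set is hyperbolic. Up to orientation it contains exactly one geodesic for each itinerary, close to the corresponding trajectory of the model.
\end{lem}

\begin{proof}
Dots now denote derivatives with respect to arc length. Outside $\cC$,
\[
\ddot r=\tfrac12\partial_rF\,\dot t^2,\qquad\ddot Z=\tfrac12\partial_ZF\,\dot t^2,
\]
so $r$ and $|Z|^2$ are convex there by \eqref{eq:convex}. Every trapped geodesic meets $\cC$. Otherwise $r$ would be constant, so the geodesic would be a straight line in the $Z$ direction. If the maximum of $r$ or $|Z|$ on the trapped set were attained where $y_1>R$ or $|z|>R$, that function would be constant on a trapped geodesic avoiding $\cC$. Hence
\begin{equation}\label{eq:halfcyl}
y_1\le R,\qquad|z|\le R\qquad\text{on the trapped set.}
\end{equation}

On bounded sets of $y$ we have $|\dot t|\le2$, and the Euler--Lagrange equations for $y$ read
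\[
\xi=\dot y+O(1)+o(|\dot y|),\qquad\dot\xi=O(1+|\dot y|)+o(|\dot y|^2)\qquad(\epsilon\to0).
\]
Suppose that trapped geodesics passed through $\cC$ with $|\dot y|\to\infty$ as $\epsilon\to0$. After rescaling the parameter, the curves $y$ would converge to a complete straight line. This contradicts \eqref{eq:halfcyl}. So $|\dot y|\le C$ in $\cC$.

During an excursion into $y_1<-R$, the function $z$ is affine and $y_1$ is convex. While $y$ and $\dot y$ remain bounded we have $|\dot t|=1+o(1)$, and $\dot y_1$ gains at least $\delta/2$ per period. So the excursion turns round at bounded depth and returns to $\cC$. By convexity $|\dot y_1|\le C$ all along it.

Thus the trapped geodesics are graphs with $(y,dy/dt)$ in a fixed compact set. Their limits as $\epsilon\to0$ are bounded trajectories of the model. For small $\epsilon$ they therefore stay in any prescribed neighbourhood of the hyperbolic set of Lemma~\ref{lem:model}. Structural stability and expansivity of hyperbolic sets \cite[Chapter~18]{KH} give the result.
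\end{proof}

\subsection{Proof of Proposition \ref{prop:geom}}

For $g_\epsilon^0$, property (ii) only holds approximately. We make it exact by an admissible correction in the slab $1\le t\le2$ of the lens. Put
\[
\ell_j=\tau+\epsilon^2\mathcal A_j,\qquad\Sigma=\{t+\epsilon^2S(3,y)=3\}.
\]
Parametrize $\Sigma$ by the label $x$ of the trajectory of $\mathcal L$ through $(3,y)$. The geodesics normal to $\Sigma$ converge to the trajectories of $\mathcal L$. So normal coordinates $(\varsigma,x)$, with $\varsigma=3$ on $\Sigma$, exist for $1/2\le t\le4$ and $x$ near $Q$. In these coordinates
\[
g_\epsilon^0=d\varsigma^2+\epsilon^2\sum k_{ab}\,dx_adx_b,\qquad\varsigma=t+\epsilon^2(S(t,y)+o(1)).
\]

Now follow for one turn the normal geodesics that start near $V_j$. They foliate the part of the slab $1/2\le t\le5/2$ where $x$ is near $H_j$. At a point of this region, let $x'$ be the image of the starting point under $f_j$. Let $\varsigma'$ be $3-\ell_j$ plus the length travelled. The Gauss lemma gives
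\[
g_\epsilon^0=d\varsigma'^2+\epsilon^2\sum k'_{ab}\,dx'_adx'_b.
\]
By convergence to the model and the definition of $\mathcal A_j$, we have in $C^\infty$
\[
x'=x+o(1),\qquad\varsigma'=\varsigma+o(\epsilon^2),\qquad k'=k+o(1).
\]

Let $\psi(t)$ equal $1$ for $t\le1$ and $0$ for $t\ge2$, and define
\[
(\varsigma'',x'',k'')=\psi\,(\varsigma',x',k')+(1-\psi)(\varsigma,x,k),\qquad
g_j''=d\varsigma''^2+\epsilon^2\sum k''_{ab}\,dx''_adx''_b .
\]
Then $g_j''=g_\epsilon^0$ for $t\notin[1,2]$, and $g_j''-g_\epsilon^0=o(\epsilon^2)$ in $C^\infty$. The curves $x''=\mathrm{const}$ are geodesics of $g_j''$ with arc length $\varsigma''$. Take cutoffs $\zeta_j(x)$ with disjoint supports, equal to $1$ near $H_j$, and set
\[
g_\epsilon=g_\epsilon^0+\sum_j\zeta_j\,(g_j''-g_\epsilon^0).
\]
This family is admissible. A geodesic leaving $\Sigma$ normally at $x$ near $V_j$ continues as the curve $x''=f_j(x)$. It therefore reaches $\Sigma$ normally at $f_j(x)$, after length exactly $\ell_j$.

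The zeros of $\det\partial y/\partial x$ in the model are simple, and the Jacobi fields converge in $C^1$. So there are exactly $j$ focal points for small $\epsilon$, which proves (ii). The normal geodesics over $K$ realize every itinerary, so Lemma~\ref{lem:trapped} gives (iii). Since $\mathcal A_0\ne\mathcal A_1$, we can choose $\epsilon$ with $\ell_1/\ell_0$ rational. \qed

\section{Proof of Theorem \ref{thm:counter}}\label{sec:free}

Let $g$ be the metric of Proposition~\ref{prop:geom}; it remains to prove (iii). Resonances are symmetric under $\lambda\mapsto-\bar\lambda$, and bounded sets contain finitely many. So suppose, for a contradiction, that there is a sequence of resonances with
\[
h^{-1}=\Re\lambda\to+\infty,\qquad-A\le\Im\lambda\le0.
\]
We may assume that $e^{i\lambda\ell_0}$ and $e^{i\lambda\ell_1}$ converge. We use the standard calculus of semiclassical wave front sets \cite{DZ,Zw12}.

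\subsection{Reduction to the hypersurface}

Let $u_h$ be a resonant state, normalized in $L^2$ of a large ball. For a cutoff $\chi$ supported in that ball and equal to $1$ near the perturbation,
\[
(1-\chi)u_h=R_0(\lambda)[\Delta,\chi]u_h,
\]
where $R_0$ is the free resolvent. Away from the diagonal its kernel is $e^{i|x-y|/h}$ times a symbol. So $u_h$ is locally polynomially bounded, and far away $\WF_h(u_h)$ contains only outgoing covectors.

By ellipticity and propagation of singularities, $\WF_h(u_h)$ is a non-empty closed invariant subset of the unit cosphere bundle. It is therefore contained in the set $\Go$ of points with bounded past, and it meets $\Gamma$. We show that it does not meet the positively oriented half of $\Gamma$. The same proof applies to the other half, with the horseshoe $(f_j^{-1})$.

Identify a neighbourhood of the zero section in $T^*\Sigma$ with the unit covectors over $\Sigma$ close to the positive normal. Let $\kappa$ be the return map. Let $v_h$ be the restriction to $\Sigma$ of the part of $u_h$ microlocalized near the positive normal, written as a half-density in the coordinate $x$. Microlocal solutions of the equation are determined by these Cauchy data. Their transfer along the flow is a Fourier integral operator associated with $\kappa$, the monodromy operator of \cite{SZ02,NSZ}. Thus $v_h=M_jv_h$ microlocally near $H_j\times\{0\}$.

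By Proposition~\ref{prop:geom}(ii), $\kappa(x,0)=(f_j(x),0)$ near $V_j$. So $\kappa$ has a generating function $\varphi_j(x,\xi)=f_j^{-1}(x)\cdot\xi+O(|\xi|^2)$ near this set, and $M_j$ has the form
\begin{equation}\label{eq:fio}
w\mapsto\frac1{(2\pi)^d}\int e^{i\varphi_j(x,h\xi)/h}\,b_j(x,h\xi;h)\,\hat w(\xi)\,d\xi,
\end{equation}
with $b_j$ bounded in $C_0^\infty$.

To find $b_j(x,0;h)$, apply $M_j$ to a smooth function independent of $h$. This is geometrical optics for the wave front $\Sigma$. The phase is $\lambda$ times the length, the amplitude is transported as a half-density, and each simple focal point contributes a factor $-i$ \cite{Dui}. Hence, for $x$ near $H_j$,
\begin{equation}\label{eq:cancel}
b_j(x,0;h)\to\mathsf c_j:=\lim e^{i\lambda\ell_j}(-i)^j|\det A_j|^{-1/2},\qquad\mathsf c_2=-\mathsf c_0,\quad\mathsf c_3=-\mathsf c_1.
\end{equation}

We next localize this relation. Let $\cN_0$ be the part of $\Go$ over a large closed ball. The compact sets $\Phi^{-T}(\cN_0)$ are neighbourhoods of $\Gamma$ in $\Go$ and decrease to $\Gamma$ as $T\to\infty$. The backward flow maps each of them into its relative interior. Intersecting with the section, we get arbitrarily small compact neighbourhoods $\cN$ of $K\times\{0\}$ in $\Go\cap T^*\Sigma$ with $\kappa^{-1}(\cN)\subset\operatorname{int}\cN$.

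Choose $a\in C_0^\infty(T^*\Sigma)$, supported close to $K\times\{0\}$, with $a=1$ near $\kappa^{-1}(\cN)$ and $\supp a\cap\Go\subset\cN$. Write $a=\sum a_j$ with $a_j$ supported over $H_j$, and put $w_h=\Op_h(a)v_h$. Since $\WF_h(v_h)\subset\Go$, we have $v_h=w_h$ microlocally on $\kappa^{-1}(\supp a)$. Therefore
\begin{equation}\label{eq:fixed}
w_h=\cM_hw_h+O(h^\infty),\qquad\cM_h=\sum_j\Op_h(a_j)M_j,
\end{equation}
with a remainder that is negligible in every Sobolev norm.

Modulo such a remainder, each term of $\cM_h$ again has the form \eqref{eq:fio}. Its amplitude is supported in $H_j\times\{|\xi|\le\xi_0\}$, where $\xi_0$ is as small as we wish. At $\xi=0$ it converges to $\mathsf c_j\chi_j$, where $\chi_j=a_j(\cdot,0)$ equals $1$ near $K\cap H_j$. The operators $\cM_h$ are bounded on $L^2$ by a constant $C_0$.

It suffices to prove that $w_h=O(h^\infty)$. Indeed $a=1$ near $K\times\{0\}$, and every trapped geodesic crosses $\Sigma$.

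\subsection{A uniform anisotropic estimate}

Write $\|\xi\|=\max(|\xi_u|,|\xi_s|)$, and define the weight
\[
W(\xi)=\begin{cases}\max(1,|\xi_u|),&|\xi_u|\ge|\xi_s|,\\ \max(1,|\xi_s|)^{-1},&|\xi_u|<|\xi_s|.\end{cases}
\]
For $k\in\mathbb Z$, let $\Pi_k$ be the Fourier projection onto $\{2^k\le W<2^{k+1}\}$. On this set $\langle\xi\rangle\asymp2^{|k|}$. For an integer $m\ge1$ put
\[
\|w\|_*=\sup_k2^{mk}\|\Pi_kw\|_{L^2},\qquad\text{so that}\qquad C^{-1}\|w\|_{H^{-m-1}}\le\|w\|_*\le C\|w\|_{H^m}.
\]

\begin{lem}\label{lem:LY}
Uniformly in $h$, $\ \|\cM_hw\|_*\le2^{1-m}C_0\|w\|_*+C_m\|w\|_{H^{-m-2}}$.
\end{lem}

\begin{proof}
The matrix $A_j^{-1}$ contracts $\xi_u$ and expands $\xi_s$, by a factor of at least $8$. Checking the two cases in the definition of $W$, we find that
\[
\|\xi\|\ge4,\quad|\xi'-A_j^{-1}\xi|\le\|\xi\|/8\quad\Longrightarrow\quad W(\xi')\le W(\xi)/2.
\]
In Fourier variables, the kernel of the $j$-th term of $\cM_h$ is an integral in $x$ with phase $\varphi_j(x,h\xi)/h-x\cdot\xi'$. If $\xi_0$ is small, then on the support of the amplitude
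\[
|h^{-1}\partial_x\varphi_j(x,h\xi)-A_j^{-1}\xi|\le\|\xi\|/16,
\]
and the higher $x$-derivatives of the phase are $O(|\xi|)$.

Suppose that $W(\xi')>W(\xi)/2$ and that $|\xi|+|\xi'|$ is large. Then the gradient of the phase is at least $c(|\xi|+|\xi'|)$. Integration by parts shows that the kernel is $O((1+|\xi|+|\xi'|)^{-\infty})$ in this region, uniformly in $h$. Hence
\[
2^{mk}\Big\|\Pi_k\cM_h\sum_{l\le k}\Pi_lw\Big\|_{L^2}\le C_m\|w\|_{H^{-m-2}}.
\]
The terms with $l>k$ contribute at most $C_0\sum_{l>k}2^{m(k-l)}\|w\|_*\le2^{1-m}C_0\|w\|_*$.
\end{proof}

Fix an integer $k_0$ with $8^{-k_0}\sum|\mathsf c_j|<1$. Then fix $m>k_0+1+d$ with $2^{1-m}C_0\le1/2$.

Suppose that $w_h$ is not $O(h^\infty)$. Its frequencies are $O(1/h)$, so along a subsequence $\|w_h\|_*$ is bounded below by a power of $h$. We may then normalize $\|w_h\|_*=1$ and keep \eqref{eq:fixed}. Lemma~\ref{lem:LY} gives $\|w_h\|_{H^{-m-2}}\ge c>0$. The $w_h$ are supported in $Q$ and bounded in $H^{-m-1}$. So a further subsequence converges in $H^{-m-2}$ to some $w\ne0$ with $\|w\|_*\le1$.

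Pair \eqref{eq:fio} with a test function and integrate in $x$ first. The resulting function of $\xi$ is rapidly decreasing, uniformly in $h$, and converges pointwise. We can therefore pass to the limit in \eqref{eq:fixed}:
\begin{equation}\label{eq:limit}
w=\sum_j\mathsf c_j\,\chi_j\cdot(w\circ f_j^{-1}).
\end{equation}

\subsection{The limit equation has no solution}

We show that \eqref{eq:limit} forces $w=0$. Iterating it gives $\supp w\subset Q_u\times K_s$. For each multi-index $\alpha$, consider the moment
\[
\mu_\alpha(x_u)=\int w(x_u,x_s)\,x_s^\alpha\,dx_s.
\]
The bound $\|w\|_*\le1$ implies $\langle\xi_u\rangle^{m-1}\langle\xi_s\rangle^{-2m}\hat w\in L^2$. Hence $\mu_\alpha\in H^{m-1}\subset C^{k_0}$.

Let $U\subset Q_u$ be the open $\varepsilon$-neighbourhood of $K_u$, with $\varepsilon$ so small that $\chi_j=1$ near $U\times f_j^+(K_s)$ for each $j$. Then $f_j^-(U)\subset U$. We prove by induction on $|\alpha|$ that $\mu_\alpha=0$ on $U$.

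If the lower moments vanish on $U$, then \eqref{eq:limit} gives
\[
\mu_\alpha=\sum_j\mathsf c_j\,|\det df_j^+|\,(df_j^+)^\alpha\,\mu_\alpha\circ f_j^-\qquad\text{on }U,
\]
where $(df_j^+)^\alpha$ is the corresponding monomial in the diagonal entries. So each derivative $\psi=\partial^\beta\mu_\alpha$ with $|\beta|\le k_0$ satisfies on $U$ an equation
\begin{equation}\label{eq:moment}
\psi=\sum_j\mathsf c_j'\,\psi\circ f_j^-,\qquad|\mathsf c_j'|\le8^{-|\beta|}|\mathsf c_j|,\qquad\sum_j\mathsf c_j'=0.
\end{equation}
The last identity follows from \eqref{eq:cancel} and $A_{j+2}=A_j$.

If $|\beta|=k_0$, taking the supremum over $U$ in \eqref{eq:moment} gives $\psi=0$. If all derivatives of order $|\beta|+1$ vanish on $U$, then $\psi$ is locally constant there. Iterating \eqref{eq:moment},
\[
\psi(x_u)=\sum_{j_1,\dots,j_N}\mathsf c_{j_1}'\cdots\mathsf c_{j_N}'\,\psi(f_{j_N}^-\cdots f_{j_1}^-x_u).
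\]
For large $N$ the set $f_{j_N}^-\cdots f_{j_2}^-(Q_u)$ is a connected subset of $U$. The last factor is then independent of $j_1$, and the sum over $j_1$ vanishes. By downward induction on $|\beta|$ we get $\mu_\alpha=0$ on $U$.

Since $w$ has compact support and all its moments vanish on $U$, we have $w=0$ over $U$. All long compositions of the $f_j^-$ map $Q_u$ into $U$, so iterating \eqref{eq:limit} gives $w=0$ everywhere. This contradiction shows that $w_h=O(h^\infty)$, and Theorem~\ref{thm:counter} is proved. \qed

\section{Proof of Proposition \ref{prop:trace}}\label{sec:trace}

We compare the propagator near each closed orbit with a metaplectic operator, in the spirit of Combescure, Ralston and Robert \cite{CRR}. Put
\[
h=\lambda^{-1},\qquad U(t)=e^{-it\sqrt P},\qquad\varepsilon=\frac1{4n+10},\qquad\delta=h^{1/2-\varepsilon}.
\]
We write $\tO(x)$ for a quantity bounded by $Ce^{CT}x$, where $C$ depends only on $M$, $P$ and $\phi$. The constant $c$ is chosen so small that each of the finitely many factors $e^{CT}$ below is at most $h^{-\varepsilon/4}$.

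\subsection{Localization}

Let $\Pi$ be a cutoff equal to $1$ on $M_1\cup\{|x|\le R_0+2T\}$ and supported within distance $1$ of this set. By finite speed of propagation in $M_0$,
\[
\langle u,\phi_Te^{i\lambda t}\rangle=\Tr\int\phi_T(t)e^{it/h}\,\Pi U(t)\Pi\,dt+O(h^\infty).
\]
Indeed, the diagonal of the free wave kernel is smooth for $t>0$, and $U(-t)$ contributes a rapidly decreasing function of $\lambda+\sqrt P$.

Near $q=1$, the operator $h\sqrt P$ is semiclassical pseudodifferential. On half-densities its Weyl symbol is $q+O(h^2)$ in every chart. Let $\chi$ be a cutoff near $q=1$ with $|\partial^\alpha\chi|\le C_\alpha\delta^{-|\alpha|}$. We use Egorov's theorem for logarithmic times (\cite[Chapter~11]{Zw12}, \cite{DyG}). For $|t|\le T+2$, it says that $U(t)\chi^wU(-t)$ is a pseudodifferential operator with symbol in $S_{1/2-\varepsilon/2}$, microsupported in $\Phi^t(\supp\chi)$. In particular $\Tr U(t)\chi^w=O(h^\infty)$ if $\Phi^t(\supp\chi)$ is at distance at least $\delta$ from $\supp\chi$.

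The integration in $t$ localizes to $|q-1|\le\delta$ modulo $O(h^\infty)$. Take a partition of unity at scale $\delta$. By Lemma~\ref{lem:orbits}(iii), only pairs $(\rho,t)$ with
\[
d(\rho,\gamma)+|t-\ell(\gamma)|\le\delta_1/2\qquad\text{for some }\gamma\in\mathscr P
\]
contribute, where $\delta\le\delta_1=\tO(\delta)$. By parts (i) and (ii) of the lemma, these sets are $\tO(1)$ disjoint, well separated embedded tubes.

Let $\vartheta\in C_0^\infty(\R)$ equal $1$ on $[-1,1]$. For each $\gamma$, cover its $\delta_1$-neighbourhood by a microlocal partition of unity made of $\tO(1/\delta)$ cutoffs $\chi$ as above, each supported in a ball of radius $2\delta_1$ centred on $\gamma$. Modulo $O(h^\infty)$, the trace is the sum of the terms
\[
I_{\gamma,\chi}=\int\phi_T(t)\,\vartheta\Big(\frac{t-\ell(\gamma)}{\delta_1}\Big)e^{it/h}\Tr\big(U(t)\chi^w\big)\,dt .
\]
The energy cutoff has been dropped here. This is allowed because the factor $\vartheta$ still localizes to $|q-1|\le\delta$, as $\delta\delta_1\ge h^{1-2\varepsilon}$.

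\subsection{Quadratic approximation}

Let $\rho_0\in\gamma$ be the centre of the ball supporting $\chi$. Cover the orbit $\rho_t=\Phi^t\rho_0$, $0\le t\le\ell(\gamma)$, by $O(T)$ successive charts. In each chart, conjugate by the phase space translation to $\rho_t$. This removes the constant and linear parts of the Taylor expansion of $q$ at $\rho_t$, and produces the phase $h^{-1}\int(\xi\,dx-q\,dt)$. That phase vanishes because $q$ is homogeneous of degree one.

By Egorov's theorem, $U(t)\chi^w$ is microlocalized within $\tO(\delta)$ of $\rho_t$. There the symbol differs from its quadratic Taylor polynomial by $\tO(\delta^3)$. By Duhamel's formula, replacing it by that polynomial costs $\tO(\delta^3/h)$ in operator norm. At each change of chart, replacing the change of variables by its metaplectic approximation at $\rho_t$ costs the same. Thus, in coordinates centred at $\rho_0$,
\[
U(\ell(\gamma))\chi^w=\cU\chi^w+\tO(\delta^3/h),
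\]
where $\cU$ is the metaplectic quantization of $d\Phi^{\ell(\gamma)}(\rho_0)$ obtained by continuation along $\gamma$. Likewise, for $|t'|=\tO(\delta)$, we may replace $e^{it'/h}U(t')$ by $e^{-it'dq(\rho_0)^w/h}$ with the same error.

The trace norm of $\chi^w$ is $\tO(\delta^{2n}h^{-n})$, and the time interval has length $\tO(\delta)$. So these replacements change $I_{\gamma,\chi}$ by
\[
\tO(\delta^{2n+4}h^{-n-1})=\tO(\delta h^{2\varepsilon}).
\]
Replacing $\phi_T(t)$ by $\phi_T(\ell(\gamma))$ costs less than this.

\subsection{Stationary phase}

The map $d\Phi^{\ell(\gamma)}$ fixes both $H_q$ and the radial vector field. So there are linear symplectic coordinates $(x_1,\xi_1,\zeta)$, with uniformly bounded change of basis, in which $dq=\xi_1$ and $d\Phi^{\ell(\gamma)}=\mathrm{Id}\oplus P_\gamma$. Then $\cU=1\otimes\cU'$, where $\cU'$ quantizes $P_\gamma$.

The Weyl symbol of $\cU'$ is a Gaussian in $\zeta$. Its modulus is $2^{n-1}|\det(1+P_\gamma)|^{-1/2}$, and its quadratic phase is given by the Cayley transform of $P_\gamma$. By Lemma~\ref{lem:orbits}(i), this quadratic form has an inverse of norm $\tO(1)$. Its integral against $(2\pi h)^{1-n}d\zeta$ is $\sigma_\gamma|\det(1-P_\gamma)|^{-1/2}$, the constant being the Maslov factor \cite{CRR,DG}.

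The approximate value of $I_{\gamma,\chi}$ is therefore
\[
\frac{\phi_T(\ell(\gamma))e^{i\ell(\gamma)/h}}{(2\pi h)^n}\int\vartheta(t'/\delta_1)\,e^{-it'\xi_1/h}\,\cU'(\zeta)\,\chi(x_1,\xi_1,\zeta)\,dt'\,d\xi_1\,d\zeta\,dx_1,
\]
where $\cU'(\zeta)$ denotes the Weyl symbol. The phase is a non-degenerate quadratic form in $(t',\xi_1,\zeta)$, and the amplitude varies on scales at least $\delta$. Stationary phase thus has relative error $\tO(h/\delta^2)=\tO(h^{2\varepsilon})$, which also covers the lower order terms of the partition of unity. We obtain
\[
I_{\gamma,\chi}=\frac{\sigma_\gamma\,\phi_T(\ell(\gamma))\,e^{i\ell(\gamma)/h}}{|\det(1-P_\gamma)|^{1/2}}\int_0^{\ell^\sharp(\gamma)}\chi(\Phi^t\rho_0)\,dt+\tO(\delta h^{2\varepsilon}).
\]
Summing over the $\tO(1/\delta)$ pairs $(\gamma,\chi)$ gives $S_T(\lambda)+\tO(h^{2\varepsilon})$. This proves the proposition with $\kappa=\varepsilon$. \qed

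\end{document}
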